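# The similarity problem for Fourier algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any locally compact group. We prove that every completely bounded representation of the Fourier algebra $A(G)$ on a Hilbert space is similar to a $*$-representation. For infinite $G$ and nondegenerate representations of cb-norm at most $c$, the optimal similarity constant is exactly $c^2$ if $G$ is QSIN and exactly $c^3$ otherwise. We also prove that all *bounded* representations of $A(G)$ are similar to $*$-representations if and only if $G$ is virtually solvable.

## 1. Introduction

Smith and Spronk [SS] studied the maps $\mu\mapsto\int\sigma(s)\otimes\sigma(s)^*\,d\mu(s)$ from the measure algebra $M(G)$ into an extended Haagerup tensor product, and asked when they are isometric. Taking $\sigma$ to be the left regular representation $\lambda$ and removing the adjoint leads to the maps
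$$\Gamma^{(d)}(\mu)=\int_G\lambda(s)^{\otimes d}\,d\mu(s)\in VN(G)^{\otimes_{eh}d}.$$
These are the adjoints of the multiplication maps $A(G)^{\otimes_h d}\to C_0(G)$. Lee, Samei and Spronk [LSS] connected the isometry question for $\Gamma^{(2)}$ with the dual of Dixmier's unitarizability problem.

> **Similarity problem.** Is every completely bounded representation of $A(G)$ similar to a $*$-representation? For which $G$ does this hold for every bounded representation?

Here a *representation* is a homomorphism $\pi:A(G)\to B(H)$, and it is a $*$-representation if $\pi(\bar u)=\pi(u)^*$. It is *nondegenerate* if $\pi(A(G))H$ has dense span. Put
$$\operatorname{sim}(\pi)=\inf\{\|S\|\|S^{-1}\|: S\pi(\cdot)S^{-1}\text{ is a $*$-representation}\}.$$

### Previous results

A group is *QSIN* if $L^1(G)$ has a quasi-central bounded approximate identity. Amenable groups and SIN groups are QSIN, but a connected QSIN group is amenable [LR].

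For completely bounded representations, Brannan and Samei [BS] solved the problem for SIN groups. Brannan, Daws and Samei [BDS] solved it for amenable groups with an open SIN subgroup. The best previous results are in [LSS]: $\operatorname{sim}(\pi)\le\|\pi\|_{cb}^2$ for QSIN groups, and $\operatorname{sim}(\pi)\le\|\pi\|_{cb}^6$ for groups with an open amenable normal subgroup. The authors of [LSS] suspected that the exponent $2$ works for all groups.

None of these results covers $SL_2(\mathbb R)$. Even the question whether completely *contractive* representations are $*$-representations, which goes back to Effros and Ruan [ER], had been settled only when the identity component of $G$ is amenable. See [KY] for a recent account.

For bounded representations, the answer is positive for virtually abelian groups (see [LSS]). Choi and Samei [CS] showed that it is negative if $G$ has a discrete nonabelian free subgroup, and asked whether it is positive for amenable groups.

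### New results

We answer both parts of the problem for all locally compact groups.

**Theorem A.** *Every completely bounded representation $\pi$ of $A(G)$ extends to a representation of $C_0(G)$ of cb-norm at most $\|\pi\|_{cb}^3$, and is similar to a $*$-representation. If $\pi$ is nondegenerate, then $\operatorname{sim}(\pi)\le\|\pi\|_{cb}^3$. Every completely contractive representation of $A(G)$ is a $*$-representation.*

**Theorem B.** *If $G$ is infinite and $c\ge1$, then*
$$\sup\{\operatorname{sim}(\pi):\pi\text{ nondegenerate},\ \|\pi\|_{cb}\le c\}=\begin{cases}c^2&\text{if $G$ is QSIN},\\ c^3&\text{otherwise.}\end{cases}$$

The upper bound $c^2$ is the theorem of [LSS]. Theorem B shows that the exponent $2$ fails for every group not covered by that theorem. The proofs also show that $\Gamma^{(3)}$ is always isometric, while $\Gamma^{(2)}$ is bounded below only if $G$ is QSIN.

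**Theorem C.** *The following are equivalent:*

1. *every bounded representation of $A(G)$ is similar to a $*$-representation;*
2. *every bounded representation of $A(G)$ is completely bounded;*
3. *$G$ is virtually solvable, that is, it has a solvable subgroup of finite index.*

*If these conditions fail, there are counterexamples of norm at most $c$ for every $c>1$.*

For example, (1) holds for the Heisenberg group and the $ax+b$ group. It fails for $SU(2)$ and for the amenable discrete group of finitary permutations of $\mathbb N$.

Theorem A is proved in Section 3, Theorem B in Section 4, and Theorem C in Sections 5 and 6.

## 2. Preliminaries

We use left Haar measure, with modular function $\Delta$. "Neighbourhood" means neighbourhood of the identity $e$. On $L^2(G)$ put
$$\lambda(s)\xi(x)=\xi(s^{-1}x),\qquad \rho(s)\xi(x)=\Delta(s)^{1/2}\xi(xs),\qquad J\xi(x)=\Delta(x)^{-1/2}\xi(x^{-1}).$$
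Then $J$ is a self-adjoint unitary and $J\lambda(s)J=\rho(s)$. Let $\gamma(s)=\lambda(s)\rho(s)$ be the conjugation representation. We write $M_f$ for multiplication by $f$, and $L_tu(s)=u(t^{-1}s)$.

By [St, Theorem 2.6], after taking square roots, $G$ is QSIN exactly when the following holds.

**(Q)** For every compact $K$, neighbourhood $V$ and $\varepsilon>0$, some unit vector $\xi\in L^2(G)$ supported in $V$ satisfies $\sup_{s\in K}\|\gamma(s)\xi-\xi\|<\varepsilon$.

For standard facts about $A(G)$ see [KL]. It carries the operator space structure of the predual of $VN(G)$. Thus, if $\sigma$ is a multiple of $\lambda$ and $X,Y$ are contractions with finite-dimensional domains, then
$$s\mapsto Y^*\sigma(s)X\tag{1}$$
is a matrix over $A(G)$ of norm at most $1$. Every matrix of norm less than $1$ has this form. Each $L_t$ is a completely isometric automorphism. Representations are applied to matrices entrywise.

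We use Haagerup's theorem [Ha]: a completely bounded representation of a C\*-algebra is similar to a $*$-representation, and in the nondegenerate case $\|S\|\|S^{-1}\|$ can be taken equal to its cb-norm. We also use two classical facts. Contractive representations of C\*-algebras are $*$-representations, and bounded representations of commutative C\*-algebras are similar to $*$-representations.

A $*$-representation of $A(G)$ extends to $C_0(G)$, because $\pi(u)$ is normal and $u$ has spectral radius $\|u\|_\infty$. Hence a representation similar to a $*$-representation is completely bounded and satisfies
$$\|\pi(u)\|\le\operatorname{sim}(\pi)\|u\|_\infty.\tag{2}$$

Our first lemma allows us to work with uniform approximations.

**Lemma 2.1.** *Let $\pi$ be a bounded representation. Let $f$ and $w_k$ be $n\times n$ matrices over $A(G)$, all vanishing off one compact set, with $w_k\to f$ uniformly. If $\|\pi(L_tw_k)\|\le C$ for all $t$ and $k$, then $\|\pi(f)\|\le C$.*

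*Proof.* Let $g\in C_c(G)$ be a probability density. For $u\in A(G)$, the convolution $g*u=\int g(t)L_tu\,dt$ is a Bochner integral in $A(G)$. Hence $\|\pi(g*w_k)\|\le C$.

If $u$ has compact support and $\check u(s)=u(s^{-1})$, then $g*u=\langle\lambda(\cdot)\check u,g\rangle$, so $\|g*u\|_{A(G)}\le\|g\|_2\|\check u\|_2$. Therefore $g*w_k\to g*f$ entrywise in $A(G)$, and $\|\pi(g*f)\|\le C$. Now let the support of $g$ shrink to $e$. ∎

Let $E$ denote $A(G)$ with either its usual or its maximal operator space structure. For $\mu\in M(G)$ put $\|\mu\|_{E,0}=|\mu(G)|$ and, for $N\ge1$,
$$\|\mu\|_{E,N}=\sup\Big|\int a_1(s)\cdots a_N(s)\,d\mu(s)\Big|.$$
The supremum is over rectangular matrices $a_i$ over $E$, of norm less than $1$, whose product is scalar-valued. This is the norm of the functional induced by $\mu$ on $E^{\otimes_hN}$.

The next lemma is Pisier's similarity degree argument [P1], combined with the Schwarz lemma to obtain an exact threshold.

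**Lemma 2.2.** *Let $c>1$ and $0<C<c^{d+1}$. Suppose $\|\pi(u)\|\le C\|u\|_\infty$ for all $u$ and all nondegenerate representations with $\|\pi:E\to B(H)\|_{cb}\le c$. Then there is $\kappa>0$ such that*
$$\sum_{N=0}^d\|\mu\|_{E,N}\ge\kappa\|\mu\|$$
*for every compactly supported $\mu\in M(G)$.*

*Proof.* Let $\mathcal T$ be the universal unital operator algebra of $E$ [P2, Chapter 6]. It is a completion of the tensor algebra $\bigoplus_{N\ge0}E^{\otimes N}$ and contains $E$ completely isometrically. Complete contractions $E\to B(H)$ extend to unital completely contractive homomorphisms of $\mathcal T$. The projection onto degree $N$ is a contraction $\mathcal T\to E^{\otimes_hN}$.

Let $\|\mu\|=1$, $K=\operatorname{supp}\mu$ and $\delta=\sum_{N\le d}\|\mu\|_{E,N}$. For $|z|\le1$ let $q_z:\mathcal T\to C(K)$ be the homomorphism extending $u\mapsto zu|_K$. Put $I=\ker q_{1/c}$. By the Blecher–Ruan–Sinclair theorem [BL, §2.3], $\mathcal T/I$ embeds unitally and completely isometrically as a subalgebra of some $B(H)$.

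Define $\pi(u)=cu+I$. This map has cb-norm at most $c$ on $E$. The injective homomorphism $\mathcal T/I\to C(K)$ induced by $q_{1/c}$ sends $\pi(u)$ to $u|_K$. So $\pi$ is multiplicative, and $\pi(v)=1$ whenever $v=1$ on $K$. In particular $\pi$ is nondegenerate.

Let $u\in A(G)$ with $\|u\|_\infty<1$. By hypothesis there is $x\in\mathcal T$ with $\|x\|\le C$ and $q_{1/c}(x)=u|_K$. The analytic function
$$g(z)=\int q_z(x)\,d\mu=\sum_Ng_Nz^N$$
satisfies $|g|\le C$ on the unit disc and $|g_N|\le C\|\mu\|_{E,N}$. Applying the Schwarz lemma to $g-\sum_{N\le d}g_Nz^N$ gives
$$\Big|\int u\,d\mu\Big|=|g(1/c)|\le C\delta+C(1+\delta)c^{-d-1}.$$
The supremum of the left side over $u$ is $1$. Since $Cc^{-d-1}<1$, this bounds $\delta$ below independently of $\mu$. ∎

## 3. Proof of Theorem A

Every group satisfies a local form of (Q). The point of the next lemma is that $W$ does not depend on $V$.

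**Lemma 3.1.** *For every $\varepsilon>0$ there is a neighbourhood $W$ with the following property. Every neighbourhood $V$ supports a unit vector $\eta\in L^2(G)$ with $\|\gamma(x)\eta-\eta\|\le\varepsilon$ for all $x\in W$.*

*Proof.* It suffices to find $W$ and arbitrarily small compact neighbourhoods $B$ such that
$$|B\cap xBx^{-1}|\ge(1-\varepsilon^2/2)\,|B\cup xBx^{-1}|\qquad(x\in W).$$
Then $\eta=|B|^{-1/2}1_B$ works. This condition is invariant under local isomorphism, since a local isomorphism preserves Haar measure near $e$ up to a constant.

By the Iwasawa–Gluškov theorem [Gl, Theorem A], applied to an open almost connected subgroup, $G$ is locally isomorphic to $N\times L$ with $N$ compact and $L$ a Lie group. So assume $G=N\times L$.

Fix a norm on the Lie algebra of $L$ and put $D_r=\exp\{X:\|X\|\le r\}$. For $t>1$ let $W_t=\{x\in L:\|\operatorname{Ad}x^{\pm1}\|<t\}$. For $x\in W_t$ we have $D_{r/t}\subset xD_rx^{-1}\subset D_{tr}$. Moreover $|D_{r/t}|/|D_{tr}|\to t^{-2\dim L}$ as $r\to0$.

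Take $t$ close to $1$, $W=N\times W_t$ and $B=B_0\times D_r$. Here $r$ is small and $B_0$ is a small compact conjugation-invariant neighbourhood in $N$. ∎

**Proposition 3.2.** *Let $d=3$, or let $d=2$ and $G$ be QSIN. Let $f\in C_c(G;M_n)$ with $\|f\|_\infty\le1$. Then $f$ is a uniform limit of products of $d$ matrices over $A(G)$, each of norm at most $1$, and these products can be taken to vanish off one compact set.*

The two-factor formula below comes from [LSS]. The three-factor formula uses the idea of "uncomputing" from reversible computation. The first factor records $s$ coarsely. The second uses that record to make a much finer record of $s^{-1}$, with which the first record is erased. The third factor erases the fine record.

*Proof.* Fix a compact symmetric neighbourhood $U_0$ and put $K=(\operatorname{supp}f)U_0$. Given $\varepsilon>0$, take $W$ from Lemma 3.1. Choose, in this order:

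* a symmetric neighbourhood $U\subset U_0$ such that $sUs^{-1}\subset W$ and $\|f(su)-f(s)\|\le\varepsilon$ for $s\in K$, $u\in U$;
* a unit vector $\xi$ supported in $U$;
* a symmetric neighbourhood $V$ such that $\|\lambda(s^{-1}vs)\xi-\xi\|\le\varepsilon$ for $s\in K$, $v\in V$;
* a unit vector $\eta$ supported in $V$, as in Lemma 3.1.

Work on $L^2(G)\otimes L^2(G)\otimes\mathbb C^n$, with group variables $x$ and $y$. Let $\lambda_1$ and $\lambda_2$ denote $\lambda$ acting on the first and second factors. Define the following contractions:

* $T_1$ acts, for each fixed $x$, as $\gamma(x)^{-1}\otimes f(x)$ on the last two factors;
* $T_2=C(1\otimes J\otimes1)$, where $C$ acts, for each fixed $y$, as $\lambda(y)$ on the first factor;
* $Xz=\xi\otimes\eta\otimes z$ and $Yz=\xi\otimes J\eta\otimes z$ for $z\in\mathbb C^n$.

Put
$$w_0(s)=Y^*\lambda_2(s)\,T_2\,\lambda_2(s)\,T_1\,\lambda_1(s)X.$$

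Let $s\in K$ and $\|z\|\le1$. The vector $\lambda(s)\xi$ is supported on points $x=su$ with $u\in U$. For such $x$,
$$\gamma(x)^{-1}\eta=\gamma(s^{-1})\gamma(su^{-1}s^{-1})\eta$$
is within $\varepsilon$ of $\gamma(s^{-1})\eta$, and $f(x)$ is within $\varepsilon$ of $f(s)$. Integrating over $x$, we see that $T_1\lambda_1(s)Xz$ is within $2\varepsilon$ of
$$\lambda(s)\xi\otimes\gamma(s^{-1})\eta\otimes f(s)z.$$
We have $J\lambda(s)\gamma(s^{-1})=J\rho(s^{-1})=\lambda(s^{-1})J$. So $(1\otimes J\otimes1)\lambda_2(s)$ sends the last vector to
$$\lambda(s)\xi\otimes\lambda(s^{-1})J\eta\otimes f(s)z.$$
The second factor here is supported on points $y=s^{-1}v$ with $v\in V$. For such $y$, the vector $\lambda(y)\lambda(s)\xi=\lambda(s^{-1}vs)\xi$ is within $\varepsilon$ of $\xi$. Applying $C$ therefore gives, with a further error of at most $\varepsilon$,
$$\xi\otimes\lambda(s^{-1})J\eta\otimes f(s)z.$$
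Finally $\lambda_2(s)$ sends this vector to $Yf(s)z$. Thus $\|w_0(s)-f(s)\|\le3\varepsilon$ on $K$.

The vectors $T_1\lambda_1(s)Xz$ and $T_2\lambda_2(s)T_1\lambda_1(s)Xz$, for $s\in K$ and $\|z\|\le1$, form a compact set. Choose a finite-rank orthogonal projection $P$ that moves each of them by at most $\varepsilon$. Then
$$w(s)=\big(Y^*\lambda_2(s)P\big)\big(PT_2\lambda_2(s)P\big)\big(PT_1\lambda_1(s)X\big)$$
is a product of three matrices of the form (1), and $\|w(s)-f(s)\|\le5\varepsilon$ on $K$. If $s\notin K$, then $sU$ misses $\operatorname{supp}f$. Hence $T_1\lambda_1(s)X=0$ and $w(s)=0=f(s)$.

Now suppose $G$ is QSIN. Choose $\xi$ so that in addition $\|\gamma(s)\xi-\xi\|\le\varepsilon$ on $K$. On $L^2(G)\otimes\mathbb C^n$ take $Xz=\xi\otimes z$, $Yz=J\xi\otimes z$ and
$$w_0(s)=Y^*\lambda(s)JM_f\lambda(s)X.$$
Since $\lambda(s)J\lambda(s)=J\gamma(s)$, we get $\|w_0(s)-f(s)\|\le2\varepsilon$ on $K$. Insert one finite-rank projection as before. ∎

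**Proof of Theorem A.** Let $d$ be as in Proposition 3.2. Each product $w$ given there satisfies $\|\pi(L_tw)\|\le\|\pi\|_{cb}^d$. By Lemma 2.1,
$$\|\pi(f)\|\le\|\pi\|_{cb}^d\|f\|_\infty$$
for every square matrix $f$ over $A(G)\cap C_c(G)$. This algebra is dense in both $A(G)$ and $C_0(G)$. So $\pi$ extends to a representation of $C_0(G)$ of cb-norm at most $\|\pi\|_{cb}^d$. The facts about C\*-algebras in Section 2 now give Theorem A, and also both upper bounds in Theorem B. ∎

## 4. Proof of Theorem B

The main task is to construct, for a non-QSIN group, measures $\mu$ with $\|\mu\|\ge1/4$ and $\|\Gamma^{(2)}(\mu)\|$ arbitrarily small.

**Lemma 4.1.** *Suppose $G$ is not QSIN and $\varepsilon>0$. There are a probability density $\nu\in C_c(G)$ and a neighbourhood $O$ such that $\|\gamma(\nu)\xi\|\le\varepsilon\|\xi\|$ for all $\xi$ supported in $O$.*

*Proof.* Since (Q) fails, there are a compact $K\ni e$, a neighbourhood $V$ and $\delta>0$ such that $\sup_{s\in K}\|\gamma(s)\xi-\xi\|\ge\delta\|\xi\|$ for all $\xi$ supported in $V$. Choose probability densities $p,q\in C_c(G)$ and a constant $b$ with $L_sp\le bq$ for all $s\in K$. Choose a neighbourhood $V_1$ with $xV_1x^{-1}\subset V$ for $x\in\operatorname{supp}p$.

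For a unit vector $\xi$ supported in $V_1$, define $t\ge0$ by
$$t^2=1-\|\gamma(q)\xi\|^2=\int q(x)\|\gamma(x)\xi-\gamma(q)\xi\|^2dx.$$
Then $\|\gamma(s)\gamma(p)\xi-\gamma(q)\xi\|\le bt$ for $s\in K$. Since $\gamma(p)\xi$ is supported in $V$, it follows that
$$\delta\big(\sqrt{1-t^2}-bt\big)\le2bt.$$
So $t$ is bounded away from $0$. Hence $\gamma(q)$ has norm $r<1$ on the vectors supported in $V_1$.

Take $\nu=q^{*N}$ with $r^N\le\varepsilon$. Take $O$ with $xOx^{-1}\subset V_1$ for all $x\in(\operatorname{supp}q\cup\{e\})^N$. ∎

Let $\zeta\in C_c(G)$ with $\|\zeta\|_2=1$. A *$\zeta$-orbit* is a function
$$a(s)=\lambda(s)\zeta\otimes\sigma(s)\theta,$$
where $\sigma$ is any continuous unitary representation and $\theta$ is a unit vector. For real $g\in C_c(G)$ put $\omega_g(x)=\|g(\cdot\,x)-g\|_2$. For operators, $\|\cdot\|_p$ denotes the Schatten norm.

**Lemma 4.2.** *For each $\zeta$-orbit $a$ there are a unit vector $\xi\in L^2(G)$, a partial isometry $U$ and a bounded positive operator $R$ on $L^2(G)$ such that*
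$$a(s)=U\lambda(s)\xi,\qquad R\alpha=\int\alpha(s)\lambda(s)\xi\,ds\quad(\alpha\in C_c(G)).$$
*Moreover, for every real $g\in C_c(G)$,*
$$\|[R,M_g]\|_2^2=\int|\xi(x)|^2\omega_g(x)^2dx\le2\sup_{x\in\operatorname{supp}\zeta}\omega_g(x)^2.\tag{3}$$

*Proof.* Define $A\alpha=\int\alpha(s)a(s)\,ds$. As a vector-valued function on $G$, $A\alpha$ is bounded pointwise by $|\alpha|*|\zeta|$. So $A$ extends to a bounded operator on $L^2(G)$, and it intertwines $\lambda$ with $\lambda\otimes\sigma$.

Let $A=UR$ be its polar decomposition. Then $U$ is also an intertwiner, and $a(e)$ lies in the closure of the range of $A$. The vector $\xi=U^*a(e)$ gives the first two formulas.

The operator $R$ has kernel $\xi(s^{-1}t)$, which gives the equality in (3). In the same way,
$$\|AM_g-(M_g\otimes1)A\|_2^2=\int|\zeta|^2\omega_g^2.$$

We now use the following known inequality (compare [AY]) for bounded operators $D=D^*$ and $Z$:
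$$\|[\,|D|,Z]\|_2\le\|[D,Z]\|_2.$$
Here is the proof. Left and right multiplication by $D$ are commuting self-adjoint operators on the Hilbert–Schmidt class. For a polynomial $p$, the commutator $[p(D),Z]$ is obtained from $[D,Z]$ by applying the function $(p(x)-p(y))/(x-y)$ of this pair. Approximate $|t|$ uniformly on $[-\|D\|,\|D\|]$ by polynomials with $|p'|\le1$.

Apply this inequality to $D=\begin{pmatrix}0&A^*\\A&0\end{pmatrix}$ and $Z=M_g\oplus(M_g\otimes1)$. Since $|D|=R\oplus|A^*|$, we obtain (3). ∎

**Lemma 4.3.** *Let $\varepsilon,\nu,O$ be as in Lemma 4.1. If the support of $\zeta$ lies in a sufficiently small neighbourhood, then for all $\zeta$-orbits $a,a'$ and all contractions $T$,*
$$\Big|\int\langle Ta(s),a'(s^{-1})\rangle\,\nu(s)\,ds\Big|\le2\sqrt\varepsilon.$$

*Proof.* Below, $o(1)$ denotes a quantity that tends to $0$ as $\operatorname{supp}\zeta$ shrinks to $e$, uniformly in $a,a',T$. Take $(\xi,U,R)$ and $(\xi',U',R')$ from Lemma 4.2.

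Choose a real $g\in C_c(G)$ with $\|g\|_2=1$ and $(\operatorname{supp}g)^{-1}\operatorname{supp}g\subset O$. Then $\omega_g\ge1$ off $O$, so (3) gives $\|1_{G\setminus O}\xi\|=o(1)$. Consequently
$$\|\gamma(\nu)\xi\|\le\varepsilon+o(1).\tag{4}$$

Put $k=\sqrt\nu$, $k'=Jk$, $X=RM_k$ and $Y=JR'M_{k'}J$. Then
$$X\alpha=\int\alpha(s)k(s)\lambda(s)\xi\,ds,\qquad Y\alpha=\int\alpha(s)k(s)J\lambda(s^{-1})\xi'\,ds,$$
where the second formula uses the substitution $s\mapsto s^{-1}$. Hence $\|X\|_2=\|Y\|_2=1$, and for every bounded $S$,
$$\operatorname{tr}(SXY^*)=\int\langle S\lambda(s)\xi,J\lambda(s^{-1})\xi'\rangle\,\nu(s)\,ds.$$
Taking $S=JU'^*TU$ shows that the integral in the statement has modulus at most $\|XY^*\|_1$. Taking $S=1$ and using (4) gives
$$|\operatorname{tr}(XY^*)|=|\langle\gamma(\nu)\xi,J\xi'\rangle|\le\varepsilon+o(1).$$

Apply (3) with $g=\sqrt k$ and $g=\sqrt{k'}$. It shows that $X$ and $Y$ are within $o(1)$, in Hilbert–Schmidt norm, of the positive operators
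$$X_+=M_{\sqrt k}RM_{\sqrt k},\qquad Y_+=JM_{\sqrt{k'}}R'M_{\sqrt{k'}}J.$$
By Hölder's inequality,
$$\|X_+Y_+\|_1\le\|X_+^{1/2}\|_4\,\|X_+^{1/2}Y_+^{1/2}\|_2\,\|Y_+^{1/2}\|_4=\big(\|X_+\|_2\|Y_+\|_2\operatorname{tr}(X_+Y_+)\big)^{1/2}.$$
Therefore $\|XY^*\|_1\le\sqrt\varepsilon+o(1)$. ∎

Two-sided translations let us pass from $\zeta$-orbits to arbitrary orbits. Define
$$[\mu]=\sup\Big|\int\langle T\sigma(s)\theta,\sigma'(s^{-1})\theta'\rangle\,d\mu(s)\Big|,$$
where the supremum is over continuous unitary representations $\sigma,\sigma'$, unit vectors $\theta,\theta'$ and contractions $T$. For the usual structure $E$ on $A(G)$, formula (1) gives
$$\|\mu\|_{E,N}\le[\mu]\qquad(N=0,1,2).\tag{5}$$
For $N<2$, take one or both representations to be trivial.

**Proposition 4.4.** *If $G$ is not QSIN and $\varepsilon>0$, there is a compactly supported measure $\mu$ with $\|\mu\|\ge1/4$ and $[\mu]\le2\sqrt\varepsilon$.*

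*Proof.* Take $\nu$ and $\zeta$ as in Lemma 4.3, and let $\Omega=\operatorname{supp}\nu$. By compactness there are orthonormal $e_1,\dots,e_n\in L^2(G)$ with
$$\sum_l|\langle\lambda(s)\zeta,e_l\rangle|^2\ge3/4\qquad(s\in\Omega\cup\Omega^{-1}).$$
Give $I=\{\pm1\}^n$ the uniform probability. Define a contraction $Z:L^2(G)\to L^2(I)$ and functions $h_i$, for $i=(i_1,\dots,i_n)\in I$, by
$$(Z\alpha)(i)=\sum_li_l\langle\alpha,e_l\rangle,\qquad h_i(s)=(Z\lambda(s)\zeta)(i).$$
Khintchine's inequality, in the form $\|h\|_{L^2}\le\sqrt3\|h\|_{L^1}$, gives $\mathbb E_i|h_i(s)|\ge1/2$ on $\Omega\cup\Omega^{-1}$.

Compact groups are QSIN, so $G$ is noncompact. Choose $p_i\in G$ ($i\in I$) so that the sets $p_i\Omega$ are disjoint. Then choose $q_j\in G$ ($j\in I$) so that all the sets $p_i\Omega q_j$ are disjoint. Define $\mu$ by
$$\int F\,d\mu=\mathbb E_{i,j}\int F(p_isq_j)\,h_i(s)\,\overline{h_j(s^{-1})}\,\nu(s)\,ds.$$
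By disjointness,
$$\|\mu\|=\int\mathbb E_i|h_i(s)|\;\mathbb E_j|h_j(s^{-1})|\,\nu(s)\,ds\ge1/4.$$

Let $F(s)=\langle T\sigma(s)\theta,\sigma'(s^{-1})\theta'\rangle$. Put $T_{ij}=\sigma'(q_j)T\sigma(p_i)$, $\theta_j=\sigma(q_j)\theta$ and $\theta_i'=\sigma'(p_i^{-1})\theta'$. Then
$$\int F\,d\mu=\int\mathbb E_{i,j}\big\langle T_{ij}\,h_i(s)\sigma(s)\theta_j,\ h_j(s^{-1})\sigma'(s^{-1})\theta'_i\big\rangle\,\nu(s)\,ds.\tag{6}$$
The families $(\theta_j)_j\in L^2(I;H_\sigma)$ and $(\theta_i')_i\in L^2(I;H_{\sigma'})$ are unit vectors. So
$$a(s)=\lambda(s)\zeta\otimes(\sigma(s)\theta_j)_j,\qquad a'(s)=\lambda(s)\zeta\otimes(\sigma'(s)\theta'_i)_i$$
are $\zeta$-orbits. The contraction $Z\otimes1$ sends $a(s)$ to $(h_i(s)\sigma(s)\theta_j)_{i,j}$, and sends $a'(s^{-1})$ to $(h_j(s^{-1})\sigma'(s^{-1})\theta'_i)_{j,i}$.

Thus (6) equals $\int\langle\widetilde Ta(s),a'(s^{-1})\rangle\nu(s)\,ds$, where
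$$\widetilde T=(Z\otimes1)^*\,\Sigma\,\Big(\bigoplus_{i,j}T_{ij}\Big)(Z\otimes1)$$
and $\Sigma$ interchanges the two indices. Since $\widetilde T$ is a contraction, Lemma 4.3 applies. ∎

**Proof of Theorem B.** The upper bounds were proved in Section 3, and the case $c=1$ follows from them. Let $c>1$ and let $C$ be the supremum in the theorem.

Suppose $G$ is not QSIN and $C<c^3$. By (2), Lemma 2.2 applies with $d=2$. Its conclusion contradicts (5) and Proposition 4.4.

It remains to show that $C\ge c^2$ for every infinite $G$. Choose $p_1,\dots,p_n,q_1,\dots,q_n\in G$ with all products $p_jq_k$ distinct. Put
$$\mu=n^{-2}\sum_{j,k}\tau^{jk}\delta_{p_jq_k},$$
where $\tau$ is a primitive $n$th root of unity. Then $\|\mu\|=1$. For any unitary representation $\sigma$, the operator $n^2\sigma(\mu)$ is the product of the row $(\sigma(p_j))$, the matrix $(\tau^{jk})$ and the column $(\sigma(q_k))$. Each has norm $\sqrt n$. So $\|\mu\|_{E,0}$ and $\|\mu\|_{E,1}$ are at most $n^{-1/2}$. Lemma 2.2 with $d=1$ now excludes $C<c^2$. ∎

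## 5. Bounded representations: solvable groups

Let $\mathcal W_d(G)$ be the set of scalar functions
$$w(s)=T_0D_1(s)T_1\cdots D_d(s)T_d,\tag{7}$$
where the $T_i$ are rectangular scalar matrices of norm at most $1$, and the $D_i$ are diagonal matrices with entries in the closed unit ball of $A(G)$. In particular $\mathcal W_0(G)$ consists of the constants of modulus at most $1$. These sets are translation invariant. For $d\ge1$, every bounded representation satisfies $\|\pi(w)\|\le\|\pi\|^d$ on $\mathcal W_d(G)$.

We use two standard theorems (see [KL]).

* *Herz:* for a closed subgroup $N$, restriction maps the open unit ball of $A(G)$ onto that of $A(N)$.
* *Leptin:* for amenable $G$, the algebra $A(G)$ has a contractive approximate identity of compactly supported functions. It tends to $1$ uniformly on compact sets.

**Proposition 5.1.** *Let $G$ be solvable of derived length at most $\ell$. Every continuous function $f$ on $G$ with $|f|\le1$ is a limit, uniformly on compact sets, of elements of $\mathcal W_{2\ell}(G)$.*

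*Proof.* We use induction on $\ell$, the case $\ell=0$ being trivial. The group $N=\overline{[G,G]}$ has derived length at most $\ell-1$. Let $\beta:G\to C$ be the canonical map into the Bohr compactification $C$ of the abelian group $G/N$. Its kernel is $N$.

Fix a nonempty compact $K\subset G$ and $\varepsilon>0$. For each $t\in K$, the induction hypothesis, Herz's theorem and translation give $f_t\in\mathcal W_{2\ell-2}(G)$ with $|f_t-f|<\varepsilon$ on $K\cap tN$. The set
$$O_t=C\setminus\beta\big(\{s\in K:|f_t(s)-f(s)|\ge\varepsilon\}\big)$$
is open and contains both $\beta(t)$ and $C\setminus\beta(K)$. Take a continuous partition of unity $(p_i)$ on $C$ subordinate to a finite subcover $(O_{t_i})$. Then
$$\Big|\sum_ip_i(\beta(s))f_{t_i}(s)-f(s)\Big|<\varepsilon\qquad(s\in K).$$

For a finite set $F\subset\widehat C$, define a column $b$ and positive matrices $P_i$ by
$$b(y)=|F|^{-1/2}(\chi(y))_{\chi\in F},\qquad P_i=|F|\int_Cp_i(y)b(y)b(y)^*dy.$$
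Orthogonality of characters gives $\sum_iP_i=1$. The function $b^*P_ib$ is the convolution of $p_i$ with a Fejér kernel, whose Fourier coefficients are $|F\cap\chi F|/|F|$. So it tends uniformly to $p_i$ as $F$ runs through a Følner net.

Let $Q$ be the isometric block column $(P_i^{1/2})_i$. For suitable $F$, the function
$$b(\beta(s))^*\,Q^*\Big(\bigoplus_if_{t_i}(s)I_{|F|}\Big)Q\,b(\beta(s))$$
is within $2\varepsilon$ of $f$ on $K$.

Taking direct sums of factorizations expresses the middle matrix as a product like (7) with $2\ell-2$ diagonal factors. Each of $b\circ\beta$ and $b^*\circ\beta$ contributes one more diagonal factor, whose entries are characters of $G$. Multiply these entries by an element of Leptin's approximate identity that is close to $1$ on $K$. The result lies in $\mathcal W_{2\ell}(G)$ and is within $3\varepsilon$ of $f$ on $K$. ∎

**Proof of (3)⇒(1) in Theorem C.** First let $G$ be solvable of derived length at most $\ell$, with $\ell\ge1$. Let $u\in A(G)$ with $\|u\|_\infty\le1$, and let $v$ belong to Leptin's approximate identity. By Proposition 5.1, $vu$ is a uniform limit of functions $vw_k\in\mathcal W_{2\ell}(G)$ supported in $\operatorname{supp}v$. Lemma 2.1 gives $\|\pi(vu)\|\le\|\pi\|^{2\ell}$. Passing to the limit in $v$ and rescaling, we obtain
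$$\|\pi(u)\|\le\|\pi\|^{2\ell}\|u\|_\infty\qquad(u\in A(G)).$$

If $G$ is virtually solvable, taking a closure gives an open solvable subgroup $G_1$ of finite index. Then $A(G)$ is the direct sum of $[G:G_1]$ translates of $A(G_1)$. So the same estimate holds with an extra factor $[G:G_1]$. Hence $\pi$ extends boundedly to $C_0(G)$ and is similar to a $*$-representation. ∎

## 6. Bounded representations: the converse

In this section $\Gamma$ is a countable discrete group. Let $\mathcal U$ be the closed unit ball of its Fourier–Stieltjes algebra. It consists of the functions $\langle\sigma(\cdot)\xi,\eta\rangle$ with $\sigma$ unitary and $\|\xi\|,\|\eta\|\le1$, and it is compact for pointwise convergence.

Define $\mathcal V_d(\Gamma)$ by (7), now with diagonal entries in $\mathcal U$. Since $1\in\mathcal U$, these sets increase with $d$. For a probability measure $\nu$ on $\Gamma$ and independent uniform signs $(\epsilon_s)_{s\in\Gamma}$, put
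$$r_d(\nu)=\mathbb E\sup_{w\in\mathcal V_d(\Gamma)}\Big|\sum_s\epsilon_s\nu(s)w(s)\Big|,\qquad r_d(\Gamma)=\inf_\nu r_d(\nu).$$
The following properties are immediate.

* $|r_d(\nu)-r_d(\nu')|\le\|\nu-\nu'\|_1$, so finitely supported measures suffice in the infimum.
* If $\nu$ is carried by a subgroup $H$, then $r_d(\nu)$ computed in $\Gamma$ is at most $r_d(\nu)$ computed in $H$. In particular $r_d(\Gamma)\le r_d(H)$.
* $r_0(\nu)\le\|\nu\|_2$, so $r_0(\Gamma)\le|\Gamma|^{-1/2}$.

We shall prove that $r_d(\Gamma)>0$ forces $\Gamma$ to be virtually solvable. The key step removes one diagonal factor from (7), in the spirit of the hybrid arguments of quantum query complexity.

**Lemma 6.1.** *Let $d,m\ge1$, and let $\nu_1,\dots,\nu_k$ be finitely supported probability measures on $\Gamma$ with average $\bar\nu$. Suppose that*
$$\sum_s\bar\nu(s)\|\sigma(s)-1\|^2\le1/m$$
*for every unitary representation $\sigma$ of dimension at most $m$. Then*
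$$r_d(\Gamma)\le\max_ir_{d-1}(\nu_i)+4/\sqrt m.$$

*Proof.* For a probability measure $\omega$ on $\Gamma$, define a continuous function on $\mathcal U$ by
$$F_\omega(u)=\sum_{a,s}\omega(a)\bar\nu(s)|u(as)-u(a)|^2.$$
We first find $\omega$ with $F_\omega\le16/m$ on all of $\mathcal U$.

Let $\omega_n$ be the $2n$-th convolution power of a symmetric probability measure with full support. In every unitary representation, $\omega_n$ converges strongly to the projection onto the invariant vectors.

Fix $u=\langle\sigma(\cdot)\xi,\eta\rangle\in\mathcal U$. Write $\sigma=\sigma_0\oplus\sigma_1$, where $\sigma_0$ is a direct sum of representations of dimension at most $m$, and $\sigma_1$ has no nonzero subrepresentation of dimension at most $m$. Decompose $\xi$, $\eta$ and $u=u_0+u_1$ accordingly. The hypothesis gives
$$F_{\omega_n}(u_0)\le\sum_s\bar\nu(s)\|(\sigma_0(s)-1)\xi_0\|^2\le1/m.$$

For fixed $s$ let $v=(\sigma_1(s)-1)\xi_1$. The operators $\sum_a\omega_n(a)\sigma_1(a)vv^*\sigma_1(a)^*$ converge in Hilbert–Schmidt norm to a positive operator $Q$ that commutes with $\sigma_1$ and has trace at most $4$. Each nonzero eigenvalue of $Q$ has multiplicity greater than $m$, so $\|Q\|\le4/m$. Hence
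$$\lim_n\sum_a\omega_n(a)|u_1(as)-u_1(a)|^2=\langle Q\eta_1,\eta_1\rangle\le4/m.$$

It follows that $\limsup_nF_{\omega_n}(u)\le10/m$ for each $u$. The bounded sequence $(F_{\omega_n}-10/m)_+$ therefore tends to $0$ pointwise, and so weakly in $C(\mathcal U)$. By Mazur's theorem, some convex combination $\omega$ of the $\omega_n$ satisfies $F_\omega\le16/m$.

Now write $w\in\mathcal V_d(\Gamma)$ as $w(t)=b(t)D(t)z$. Here $D=\operatorname{diag}(u_j)$ is the last diagonal factor, $z=T_d$, and $b(t)$ is a row of norm at most $1$. For each $a\in\Gamma$, the function $w_a(s)=b(as)D(a)z$ belongs to $\mathcal V_{d-1}(\Gamma)$. By Cauchy–Schwarz,
$$\sum_{a,s}\omega(a)\bar\nu(s)|w(as)-w_a(s)|\le\Big(\sum_j|z_j|^2F_\omega(u_j)\Big)^{1/2}\le\frac4{\sqrt m}.$$
Thus, for $\nu=\omega*\bar\nu$ and every choice of signs,
$$\Big|\sum_t\epsilon_t\nu(t)w(t)\Big|\le\frac4{\sqrt m}+\frac1k\sum_{i,a}\omega(a)\sup_{w'\in\mathcal V_{d-1}(\Gamma)}\Big|\sum_s\epsilon_{as}\nu_i(s)w'(s)\Big|.$$
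Take the supremum over $w$ and then the expectation. ∎

**Lemma 6.2.** *If $\Gamma$ contains the free group $F_2$, then $r_d(\Gamma)=0$ for all $d$.*

*Proof.* It suffices to treat $\Gamma=F_2$. We use induction on $d$, the case $d=0$ being clear. Given $\varepsilon>0$ and $m$, choose a finitely supported $\nu$ with $r_{d-1}(\nu)<\varepsilon$. Let $\ell$ bound the word lengths in its support.

Thom [Th] proved that for every $\delta>0$ there is $x\ne e$ in $F_2$ with $\|\sigma(x)-1\|\le\delta$ for all homomorphisms $\sigma:F_2\to U(m)$. Choose a conjugate $x'$ of $x$ that does not commute with $x$. Sending the generators to $x$ and $x'$ defines an embedding $\iota:F_2\to F_2$.

For $s\in\operatorname{supp}\nu$ and $\dim\sigma\le m$ we have $\|\sigma(\iota(s))-1\|\le\ell\delta$. For small $\delta$, Lemma 6.1 applies to the single measure $\iota_*\nu$. It gives $r_d(F_2)\le\varepsilon+4/\sqrt m$. ∎

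We need a standard consequence of the theorems of Tits and Jordan.

**(TJ)** *For each $m$ there is an integer $j(m)$ such that every subgroup of $U(m)$ not containing $F_2$ has a normal metabelian subgroup of index at most $j(m)$.*

Indeed, such a subgroup is virtually solvable [Ti], so the identity component $C^0$ of its closure $C$ is a torus. The extension class in $H^2(C/C^0,C^0)$ is killed by $n=|C/C^0|$, and therefore comes from the $n$-torsion subgroup of $C^0$. Hence $C=FC^0$ for a finite subgroup $F$. Jordan's theorem gives an abelian normal subgroup $A$ of $F$ with index bounded in terms of $m$. Intersect the given subgroup with $AC^0$.

Let $\mathcal H_n$ be the class of countable groups $H$ having a solvable normal subgroup $R$ such that $H/R$ is a direct product of $n$ nonabelian finite simple groups. Put $\beta_d(n)=\sup_{H\in\mathcal H_n}r_d(H)$. Passing to subgroups shows that this is nonincreasing in $n$.

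**Lemma 6.3.** *For each $d$, we have $\beta_d(n)\to0$ as $n\to\infty$.*

*Proof.* This is clear for $d=0$. For the inductive step it suffices to prove, for all $m$ and $n$, that
$$\beta_d(kn)\le\beta_{d-1}(n)+4/\sqrt m,\qquad\text{where }k=4mj(m).$$

Let $H\in\mathcal H_{kn}$, with $R$ as above of derived length $\ell$. By Lemma 6.2 we may assume that $H$ does not contain $F_2$. Split the simple factors of $H/R$ into $k$ blocks of size $n$, and let $H_1,\dots,H_k$ be the preimages of the blocks.

Since $H_i/R$ is perfect, every term of the derived series of $H_i$ maps onto it. So $H_i/H_i^{(\ell+1)}$ is a quotient of $R$. It follows that $P_i=H_i^{(\ell)}$ is perfect. It also belongs to $\mathcal H_n$.

Let $\sigma$ be a unitary representation of $H$ of dimension at most $m$. By (TJ) there is a normal subgroup $M$ of $H$, of index at most $j(m)$, with $\sigma(M)$ solvable. The normal subgroup $MR/R$ of $H/R$ is a product of simple factors and omits at most $j(m)$ of them. Hence $P_i\subset MR$ for all but at most $j(m)$ indices $i$.

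Since $\sigma(MR)$ is solvable and $P_i$ is perfect, $\sigma$ is trivial on each such $P_i$. Therefore any finitely supported probability measures $\nu_i$ on $P_i$ satisfy the hypothesis of Lemma 6.1, because $4j(m)/k=1/m$. Taking the infimum over the $\nu_i$ gives the inequality. ∎

We use two elementary facts about abstract groups. The first is that virtual solvability is closed under extensions. The second is the following local principle.

**(L)** *If every finitely generated subgroup of a group $Q$ has a solvable subgroup of index and derived length at most $n$, then so does $Q$.*

To see this, take a cluster point of those subgroups in $\{0,1\}^Q$, along the directed set of finitely generated subgroups.

**Proposition 6.4.** *If $r_d(\Gamma)>0$ for some $d$, then $\Gamma$ is virtually solvable.*

*Proof.* We use induction on $d$. If $d=0$, then $\Gamma$ is finite. Let $d\ge1$. By Lemmas 6.2 and 6.3, $\Gamma$ does not contain $F_2$, and there is $n$ such that $\Gamma$ has no subgroup in $\mathcal H_n$.

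Choose $m$ with $4/\sqrt m<r_d(\Gamma)$. Let $K$ be the intersection of all normal subgroups of $\Gamma$ of index at most $j(m)$. By (TJ), every unitary representation of $\Gamma$ of dimension at most $m$ is trivial on the second derived subgroup $K''$. Lemma 6.1 gives
$$r_d(\Gamma)\le r_{d-1}(K'')+4/\sqrt m.$$
So $r_{d-1}(K'')>0$. By induction $K''$ is virtually solvable, and hence so is $K$.

Let $R$ be the largest solvable normal subgroup of $K$. It has finite index in $K$ and is normal in $\Gamma$. Put $Q=\Gamma/R$ and $b=\max(|K/R|,j(m))$.

The group $\Gamma/K$ embeds in a product of groups of order at most $b$. A finitely generated subgroup of it has only finitely many homomorphisms to the symmetric group $S_b$, and these separate its points. Thus $\Gamma/K$ is locally finite, and so is $Q$.

Let $B$ be a finite subgroup of $Q$. It has a normal subgroup of order at most $b$ whose quotient embeds in a product of groups of order at most $b$. Hence its composition factors have order at most $b$, and its solvable radical $\operatorname{Rad}B$ has derived length at most $2b$.

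The socle of $B/\operatorname{Rad}B$ is a direct product of nonabelian simple groups. There are fewer than $n$ of them, since otherwise $\Gamma$ would have a subgroup in $\mathcal H_n$. The group $B/\operatorname{Rad}B$ acts faithfully on its socle by conjugation, so $[B:\operatorname{Rad}B]\le(b^n)!$.

These bounds do not depend on $B$. By (L), $Q$ is virtually solvable, and hence so is $\Gamma$. ∎

**End of the proof of Theorem C.** Conditions (1) and (2) are equivalent by Theorem A and Section 2. We proved (3)⇒(1) in Section 5.

Suppose that $G$ is not virtually solvable. By (L), for each $n$ some finitely generated subgroup has no solvable subgroup of index and derived length at most $n$. These subgroups generate a countable subgroup $\Gamma$ that is not virtually solvable. It need not be closed, and we give it the discrete topology.

Fix $c>1$, and suppose that every nondegenerate representation of $A(G)$ of norm at most $c$ is similar to a $*$-representation. Then a single constant $C$ satisfies $\|\pi(u)\|\le C\|u\|_\infty$ for all of them. Otherwise a direct sum of such representations would violate (2).

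Choose $d$ with $C<c^{d+1}$. Apply Lemma 2.2 to $E=\max A(G)$, on which the cb-norm of any map equals its norm. By the Blecher–Paulsen description of maximal operator spaces [P2, Chapter 3], a matrix over $E$ of norm less than $1$ factors as $TDT'$. Here $T,T'$ are scalar contractions and $D$ is diagonal with entries in the unit ball of $A(G)$. These entries restrict to elements of $\mathcal U$.

Hence every finitely supported measure $\mu$ on $\Gamma$ satisfies
$$\kappa\|\mu\|\le\sum_{N=0}^d\|\mu\|_{E,N}\le(d+1)\sup_{w\in\mathcal V_d(\Gamma)}\Big|\sum_s\mu(s)w(s)\Big|.$$
Taking $\mu(s)=\epsilon_s\nu(s)$ gives $r_d(\Gamma)\ge\kappa/(d+1)>0$, contradicting Proposition 6.4. This proves (1)⇒(3) and the last assertion of the theorem. ∎

## References

[AY] H. Araki and S. Yamagami, An inequality for Hilbert–Schmidt norm, *Comm. Math. Phys.* 81 (1981).

[BL] D. Blecher and C. Le Merdy, *Operator Algebras and Their Modules*, Oxford University Press, 2004.

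[BDS] M. Brannan, M. Daws and E. Samei, Completely bounded representations of convolution algebras of locally compact quantum groups, *Münster J. Math.* 6 (2013), 445–482.

[BS] M. Brannan and E. Samei, The similarity problem for Fourier algebras and corepresentations of group von Neumann algebras, *J. Funct. Anal.* 259 (2010), 2073–2097.

[CS] Y. Choi and E. Samei, Quotients of Fourier algebras, and representations which are not completely bounded, *Proc. Amer. Math. Soc.* 141 (2013), 2379–2388.

[ER] E. Effros and Z.-J. Ruan, Operator space tensor products and Hopf convolution algebras, *J. Operator Theory* 50 (2003).

[Gl] V. M. Gluškov, The structure of locally compact groups and Hilbert's fifth problem, *Amer. Math. Soc. Transl.* (2) 15 (1960).

[Ha] U. Haagerup, Solution of the similarity problem for cyclic representations of C\*-algebras, *Ann. of Math.* 118 (1983).

[KL] E. Kaniuth and A. T.-M. Lau, *Fourier and Fourier–Stieltjes Algebras on Locally Compact Groups*, American Mathematical Society, 2018.

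[KY] F. Khosravi and S.-G. Youn, Non-unitarizable representations of compact and discrete quantum groups, arXiv:2608.27737.

[LSS] H. H. Lee, E. Samei and N. Spronk, Similarity degree of Fourier algebras, *J. Funct. Anal.* 271 (2016), 593–609; corrigendum, arXiv:1808.08292.

[LR] V. Losert and H. Rindler, Asymptotically central functions and invariant extensions of Dirac measure, in *Probability Measures on Groups VII*, Lecture Notes in Math. 1064, Springer, 1984.

[P1] G. Pisier, The similarity degree of an operator algebra, *Algebra i Analiz* 10 (1998), 132–186; arXiv:math/9706211.

[P2] G. Pisier, *Introduction to Operator Space Theory*, Cambridge University Press, 2003.

[SS] R. R. Smith and N. Spronk, Representations of group algebras in spaces of completely bounded maps, *Indiana Univ. Math. J.* 54 (2005).

[St] R. Stokke, Quasi-central bounded approximate identities in group algebras of locally compact groups, *Illinois J. Math.* 48 (2004).

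[Th] A. Thom, Convergent sequences in discrete groups, *Canad. Math. Bull.* 56 (2013); arXiv:1003.4093.

[Ti] J. Tits, Free subgroups in linear groups, *J. Algebra* 20 (1972).
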